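\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{\bf Example}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\begin{document}

\title[Ramanujan-type supercongruences for $1/\pi^2$]{Ramanujan-type supercongruences for $1/\pi^2$: Translation in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the supercongruences modulo $p^5$ attached to the Ramanujan-type series for $1/\pi^2$ with arguments $1/7^4$, $-1/80^3$, $(3/5)^6$ and $-1/48$, for all primes $p>7$ of good reduction. They come from an exact $p$-adic identity valid for every truncation length. The proof restricts a closed differential form in two variables to the curve of a modular equation. The same construction evaluates the four series.
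\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

Throughout, $(s)_n=s(s+1)\dotsb(s+n-1)$, the letter $p$ stands for a prime, and $\bigl(\frac Dp\bigr)$ is the Legendre symbol.

\smallskip
Numerical searches by Guillera \cite{Gu03} and by Almkvist and Guillera \cite{AG} produced the formulae
\begin{align}
\label{I}
\sum_{n=0}^\infty\frac{(\frac12)_n(\frac18)_n(\frac38)_n(\frac58)_n(\frac78)_n}{n!^5}\,(1920n^2+304n+15)\,\frac1{7^{4n}}&=\frac{56\sqrt7}{\pi^2},\\
\label{II}
\sum_{n=0}^\infty\frac{(\frac12)_n(\frac13)_n(\frac23)_n(\frac16)_n(\frac56)_n}{n!^5}\,(5418n^2+693n+29)\,\frac{(-1)^n}{80^{3n}}&=\frac{128\sqrt5}{\pi^2},\\
\label{III}
\sum_{n=0}^\infty\frac{(\frac12)_n(\frac13)_n(\frac23)_n(\frac16)_n(\frac56)_n}{n!^5}\,(532n^2+126n+9)\Bigl(\frac35\Bigr)^{6n}&=\frac{375}{4\pi^2},\\
\label{IV}
\sum_{n=0}^\infty\frac{(\frac12)_n(\frac13)_n(\frac23)_n(\frac14)_n(\frac34)_n}{n!^5}\,(252n^2+63n+5)\,\frac{(-1)^n}{48^n}&=\frac{48}{\pi^2}.
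\end{align}
In each case write the summand as $t_nP(n)$, where $P$ is the quadratic polynomial and $t_n=z^n\prod_{j=1}^5(\alpha_j)_n/n!$. Put
$$
S(N)=\sum_{n=0}^{N-1}t_nP(n),
$$
and let $D=7,5,1,1$ for \eqref{I}--\eqref{IV}, respectively.

Extending observations of Van Hamme, Zudilin \cite{Zu09} conjectured that
\begin{equation}
\label{zud}
S(p)\equiv P(0)\Bigl(\frac Dp\Bigr)p^2\pmod{p^5}
\end{equation}
for the series \eqref{I}, \eqref{II} and \eqref{IV}; the later series \eqref{III} fits the same pattern. Guillera \cite{Gu24} gave a heuristic argument for an exact $p$-adic relation between $S(pN)$ and $S(N)$ that contains \eqref{zud}.

For series for $1/\pi$, such congruences have been studied by means of complex multiplication \cite{CDLNS,Be}. For $1/\pi^2$, the proofs known to us, starting with the one in \cite{Zu09}, need a Wilf--Zeilberger (WZ) pair or a summation formula with a free parameter. Tools of this kind now evaluate most of the known series \cite{CZ,Au}, but we know of no published proof of \eqref{I}--\eqref{III}, or of their supercongruences. Guillera and Zudilin \cite[Section~5]{GZ} suggested that an extension of their translation method might prove \eqref{I} and might also reach supercongruences. We carry out both suggestions.

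\begin{theorem}
\label{th1}
Take any of the series \eqref{I}--\eqref{IV} and a prime $p>7$, with $p\ne43$ for \eqref{II} and $p\ne19$ for \eqref{III}. There is a power series $R\in\Zp[[X]]$, with coefficients tending to zero, such that
\begin{equation}
\label{main}
S(pN)=\Bigl(\frac Dp\Bigr)p^2S(N)+(pN)^5\,t_N\,R(N)\qquad\text{for all }N\ge1.
\end{equation}
In particular, \eqref{zud} holds, and $S(p^s)\equiv\bigl(\frac Dp\bigr)p^2S(p^{s-1})\pmod{p^{5s}}$ for all $s\ge1$.
\end{theorem}

The condition on $p>7$ says exactly that $z$ and $1-z$ are $p$-adic units. For \eqref{I} this is the whole range conjectured in \cite{Zu09}. The archimedean statement comes out on the way.

\begin{theorem}
\label{th2}
The formulae \eqref{I}--\eqref{IV} are true.
\end{theorem}

The starting point is the square of a $_3F_2$ series, an object that Zudilin \cite{Zu07} also used in connection with $1/\pi^2$. Its coefficients satisfy a three-term recursion, and the Casoratian of this recursion is a hypergeometric term. This leads to a closed differential form $\Omega$ in two variables. On the curve of a modular equation of degree $7$, $5$, $5$ or $3$, the terms $t_nP(n)$ appear as residues of $\Omega$. The cohomology class of $\Omega$ spans a one-dimensional space, so it is an eigenvector of Frobenius, and this is the source of \eqref{main}. The construction of Frobenius structures that we use is Dwork's \cite{Dw}. The view that supercongruences reflect special Hodge and Frobenius structures is taken from \cite{RRV,LTYZ}.

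Section~\ref{s2} constructs $\Omega$. Section~\ref{s3} treats the four examples and proves Theorem~\ref{th2}. Sections~\ref{s4} and~\ref{s5} prove Theorem~\ref{th1}, and Section~\ref{s6} lists what is left open.

\section{A closed form in two variables}
\label{s2}

Fix $m\in\{3,4\}$ and put $\mu=1/m$, $\theta=x\,\d/\d x$. With Clausen's formula in mind, set
$$
F(x)={}_3F_2\biggl(\begin{matrix}\frac12,\,\frac12-\mu,\,\frac12+\mu\\1,\,1\end{matrix}\biggm|x\biggr)
={}_2F_1\biggl(\begin{matrix}\frac14-\frac\mu2,\,\frac14+\frac\mu2\\1\end{matrix}\biggm|x\biggr)^2,
\qquad f=F^2.
$$
The symmetric fourth power of this Gauss equation is given by
$$
\cL=\theta^5-x\,a(\theta)+x^2c(\theta+1),
$$
where $c(n)=n(n^2-\mu^2)(n^2-4\mu^2)$ and
$$
a(n)=(2n+1)\Bigl(n^2(n+1)^2+\bigl(\tfrac98-\tfrac52\mu^2\bigr)n(n+1)+\tfrac14-\mu^2\Bigr).
$$
The monodromy of $\cL$ is the symmetric fourth power of a hyperbolic triangle group, hence irreducible. At $0$ it is unipotent. At $1$ it is an involution with a three-dimensional fixed space. At $\infty$ the exponents are $1+j\mu$ with $|j|\le2$.

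Write $\vec g=(g,\theta g,\dots,\theta^4g)$ for the jet of a function $g$. Let $V$ be the trivial bundle of rank five on $T=\mathbb P^1\setminus\{0,1,\infty\}$, with the connection whose horizontal sections are the jets of solutions of $\cL$. For every function $g$,
$$
\nabla\vec g=(\cL g)\,e\,\frac{\d x}x,\qquad e=\bigl(0,0,0,0,(1-x)^{-2}\bigr).
$$
Since $a(-1-n)=-a(n)$ and $c$ is odd, $\cL$ is anti-self-adjoint. Lagrange's identity $\theta[\vec g,\vec h]=g\,\cL h+h\,\cL g$ therefore defines a horizontal non-degenerate symmetric form on $V$, and $[e,\vec h]=h$.

Next consider, in a variable $u$, the operator $\cM=\theta_u^5-u\,c(\theta_u+1)$ and its solution
$$
\Phi(u)=\sum_{n=0}^\infty b_nu^n,\qquad
b_n=\prod_{i=1}^n\frac{c(i)}{i^5}=\frac{(1+\mu)_n(1-\mu)_n(1+2\mu)_n(1-2\mu)_n}{n!^4}.
$$
Let $W$ be the corresponding connection of rank five on $T$. The operator $\cM$ is $\theta_u$ composed with a hypergeometric operator of order four, which is irreducible because $1\pm\mu$ and $1\pm2\mu$ are not integers. Thus $W$ has an irreducible subconnection $W_0$ of rank four with trivial quotient.

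The two operators are linked by
\begin{equation}
\label{key}
\cL_x\bigl(y\,\varphi(xy)\bigr)-\cL_y\bigl(x\,\varphi(xy)\bigr)=(y-x)\,(\cM\varphi)(xy).
\end{equation}
It suffices to check this for $\varphi=u^n$, where the terms containing $a(n)$ cancel.

From now on $u=xy$ and $Y=\{(x,y):x,y,xy\ne0,1\}$. For functions $A,B$ of two variables put
$$
\Theta(A,B)=e\otimes\vec A\,\frac{\d x}x+\vec B\otimes e\,\frac{\d y}y,
$$
where $\vec A$ is the jet in $y$ and $\vec B$ is the jet in $x$. This is a form with values in $V\boxtimes V$. The double jet $\vec h=(\theta_x^i\theta_y^jh)_{0\le i,j\le4}$ of a function $h$ satisfies $\nabla\vec h=\Theta(\cL_xh,\cL_yh)$. If $\cL_yA=\cL_xB$, then the system $\cL_xh=A$, $\cL_yh=B$ is locally solvable, so $\Theta(A,B)$ is closed. By \eqref{key}, the rule
$$
\Omega(\vec\varphi)=\Theta\bigl(x\,\varphi(xy),\,y\,\varphi(xy)\bigr)
$$
therefore defines a closed algebraic $1$-form $\Omega$ on $Y$ with values in
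$$
\mathcal E=(V\boxtimes V)\otimes u^*W^\vee.
$$
It is invariant under the involution that exchanges $x$ with $y$ and the two copies of $V$. We mark invariants of this involution by a superscript $+$.

\begin{lemma}
\label{l1}
There is a function $H$, holomorphic for $|y|<1$, $|xy|<1$, such that
$$
\nabla\vec H=\Omega(\vec\Phi)-\Theta\bigl(xf(y),0\bigr).
$$
\end{lemma}

\begin{proof}
Write $f=\sum f_nx^n$, and let $\sum\tilde f_nx^n=x+\dotsb$ solve $\cL\tilde f=x$. Both series converge for $|x|<1$. For $n\ge1$ both sequences satisfy
$$
(n+1)^5f_{n+1}-a(n)f_n+c(n)f_{n-1}=0.
$$
Put $h_{ij}=f_i\tilde f_j-\tilde f_if_j$. Then $h_{01}=1$ and $(n+1)^5h_{n,n+1}=c(n)h_{n-1,n}=b_n$. The series $H=\sum_{0\le i<j}h_{ij}x^iy^j$ converges in the stated region, because $|h_{ij}|\le e^{o(j)}$. The recursion leaves only boundary terms:
$$
\cL_yH=\sum_{i\ge0}b_ix^iy^{i+1}=y\Phi(xy),\qquad
\cL_xH=\sum_{j\ge1}(b_jx^{j+1}-f_jx)y^j=x\Phi(xy)-xf(y).\qedhere
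$$
\end{proof}

\begin{lemma}
\label{l2}
The space $H^1_{\mathrm{dR}}(Y,\mathcal E)^+$ has dimension at most one.
\end{lemma}

\begin{proof}
The singularities are regular, so we may work with complex local systems. The map $u\colon Y\to T$ is a fibre bundle with fibre $\mathbb P^1\setminus\{0,1,u,\infty\}$. On a fibre, the two factors of $V\boxtimes V$ are irreducible, and only one of them is ramified at $x=1$. Hence $V\boxtimes V$ has no invariants there, and
$$
H^1(Y,\mathcal E)^+=\Hom(W,\mathcal R^+),\qquad\mathcal R=R^1u_*(V\boxtimes V).
$$
By the Euler characteristic, $\mathcal R$ has rank $50$. The involution has two fixed points $x=\pm\sqrt u$ on a fibre, and has trace $5$ on the stalk at each of them. By Lefschetz's formula its trace on $\mathcal R$ is $-10$. So $\mathcal R^+$ has rank $20$.

Restrict cohomology classes on a fibre to small circles around $x=1$ and $y=1$. This map is onto, since the fibre remains affine when these two points are filled in. The involution exchanges the two circles, and the monodromy of $V$ at $1$ has three-dimensional coinvariants. We obtain a surjection $\mathcal R^+\to V^{\oplus3}$, whose kernel has rank five. Every map $W\to\mathcal R^+$ lands in this kernel, because $V$ is not a constituent of $W$. The maps from the irreducible system $W_0$ of rank four to a system of rank five form a space of dimension at most one.

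It remains to see that a map vanishing on $W_0$ is zero. Such a map is an element of $H^0(T,\mathcal R)=H^1(Y,V\boxtimes V)$. By the K\"unneth formula, $H^1(T\times T,V\boxtimes V)=0$. On the divisor $xy=1$ the system $V\boxtimes V$ has no invariants, as the monodromy of $V$ is unipotent at $0$ but not at $\infty$. The Gysin sequence gives $H^1(Y,V\boxtimes V)=0$.
\end{proof}

\section{Examples of formulae for $1/\pi^2$}
\label{s3}

We recall the classical parameterisations \cite{Coo}. Let $q=e^{2\pi i\tau}$, write $\eta_k=\eta(k\tau)$, and put $\ell=m-2$. For $m=3$ take $\kappa=1728$, $J=j$ and $E=E_4$. For $m=4$ take
$$
\kappa=256,\qquad J=\frac{\eta_1^{24}}{\eta_2^{24}}+128+4096\,\frac{\eta_2^{24}}{\eta_1^{24}},\qquad E=\bigl(2E_2(2\tau)-E_2(\tau)\bigr)^2.
$$
Then $x=\kappa/J$ is a Hauptmodul and $E=f(x)$ has weight four, for $\mathrm{SL}_2(\mathbb Z)$ and $\Gamma_0(2)^+$ respectively. The functions $E\log^iq$, $0\le i\le4$, span the solutions of $\cL$. The form $[\ ,\ ]$ is the $\mathrm{SL}_2$-invariant one, so it pairs $E\log^iq$ with $E\log^jq$ non-trivially only when $i+j=4$.

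Let $d$ be an odd prime. Put $y=x(d\tau)$ and $\lambda=E(d\tau)/E(\tau)$, and let $C$ be the modular curve with function field $\mathbb Q(x,y)$. Multiplication by $\lambda\in\mathbb Q(C)$ carries solutions of $\cL_x$ to solutions of $\cL_y$. On jets it induces a horizontal isomorphism $\iota\colon x^*V\to y^*V$ over $\mathbb Q(C)$, which multiplies the first coordinate by $\lambda$. As $\log q=d^{-1}\log q^d$, it multiplies $[\ ,\ ]$ by $d^{-4}$. The horizontal contraction $\langle s\otimes s'\rangle=[s,\iota^{-1}s']$ on $C$ therefore satisfies
$$
\langle\Theta(A,B)\rangle=\frac A\lambda\,\frac{\d x}x+d^4\lambda B\,\frac{\d y}y.
$$
In particular,
\begin{equation}
\label{omega}
\langle\Omega(\vec\varphi)\rangle=\varphi(u)\,\omega,\qquad
\omega=\frac{\d x}\lambda+d^4\lambda\,\d y.
\end{equation}

The involution $\tau\mapsto-1/(\ell d\tau)$ exchanges $x$ with $y$, and $\lambda$ with $d^{-4}/\lambda$. So $u$ and $\omega$ descend to the quotient of $C$. In the four examples below this quotient has genus zero, with a Hauptmodul $w=q^{-1}+\dotsb$ from \cite{CN}. We have $u=\kappa^2/\Pi(w)$, where $\Pi(w)=J(\tau)J(d\tau)$ is a polynomial.

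The form $\omega$ is regular at the cusp. In the variable $\tau$ it has poles of order at most $3$ where just one of $J(\tau)$, $J(d\tau)$ vanishes, poles of order at most $m+1$ where both vanish, and no others. This gives the denominators displayed below. The polynomial $\Pi$ and the numerator of $\omega$ are then read off from the first few terms of the $q$-expansions.

Each $\Pi$ has two distinct roots $w_1<w_2$, and the residues of $u^n\omega$ at them are opposite. We compute them from
$$
\Res_{w=w_1}\frac{\d w}{(w-w_1)^{i+1}(w-w_2)^{j+1}}=(-1)^i\binom{i+j}i(w_1-w_2)^{-i-j-1}.
$$
We also use
$$
b_n=\frac{(n+\mu)(n+2\mu)}{2\mu^2}\cdot\frac{(\mu)_n(1-\mu)_n(2\mu)_n(1-2\mu)_n}{n!^4}.
$$
In each example the outcome is
\begin{equation}
\label{res}
b_n\Res_{w=w_1}u^n\omega=\gamma\,t_nP(n),\qquad n\ge0,
\end{equation}
with a constant $\gamma\ne0$.

\begin{example}
\label{ex1}
For the series \eqref{I} take $m=4$, $d=7$ and $w=v+8/v+16$, where $v=(\eta_1\eta_7/\eta_2\eta_{14})^3$. With $\rho=w^2-112$ we have $\Pi=\rho^4$, $w_1=-4\sqrt7$ and
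$$
\omega=-256\,\frac{w^4-134w^3+3936w^2-42616w+161280}{\rho^3}\,\d w.
$$
The odd part of the numerator contributes no residue, and the even part equals $\rho^2+4160\rho+614656$. Hence
$$
\Res_{w=w_1}u^n\omega=\frac{96}{7\sqrt7}\,\frac{(\frac12)_{4n}}{(4n)!}\,\frac{1920n^2+304n+15}{(8n+2)(8n+4)\,7^{4n}},
\qquad\gamma=\frac{12}{7\sqrt7}.
$$
\end{example}

\begin{example}
\label{ex2}
For \eqref{II} take $m=3$, $d=5$ and $w=v+125/v+130$, where $v=(\eta_1/\eta_5)^6$. With $\rho=w^2-11520$ we have $\Pi=\rho^3$, $w_1=-48\sqrt5$ and
$$
\omega=-1728\,\frac{w^4-1000w^3+262710w^2-26640000w+936230400}{\rho^3}\,\d w.
$$
The even part of the numerator equals $\rho^2+285750\rho+4095360000$. Hence
$$
\Res_{w=w_1}u^n\omega=\frac{27}{32\sqrt5}\,\frac{(\frac12)_{3n}}{(3n)!}\,\frac{5418n^2+693n+29}{(6n+2)(6n+4)\,(-80)^{3n}},
\qquad\gamma=\frac{27}{256\sqrt5}.
$$
\end{example}

\begin{example}
\label{ex3}
For \eqref{III} take $m=4$, $d=5$ and $w=v+16/v+8$, where $v=(\eta_1\eta_5/\eta_2\eta_{10})^4$. Then $\Pi=w^2(w+20)^4$, $w_1=-20$ and
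\begin{gather*}
\omega=-256\,\frac{w^3-92w^2+246w-280}{w^2(w+20)^3}\,\d w,\\
\Res_{w=w_1}u^n\omega=\frac{256}{125}\,\frac{(6n)!\,(532n^2+126n+9)}{(2n)!\,(4n+2)!}\Bigl(\frac4{125}\Bigr)^{2n},
\qquad\gamma=\frac{128}{125}.
\end{gather*}
\end{example}

\begin{example}
\label{ex4}
For \eqref{IV} take $m=3$, $d=3$ and $w=v+729/v+54$, where $v=(\eta_1/\eta_3)^{12}$. Then $\Pi=w(w+192)^3$, $w_1=-192$ and
\begin{gather*}
\omega=-1728\,\frac{w^2-588w+5760}{w(w+192)^3}\,\d w,\\
\Res_{w=w_1}u^n\omega=\frac9{16}\,\frac{(4n)!\,(252n^2+63n+5)}{n!\,(3n+2)!}\Bigl(-\frac9{4096}\Bigr)^n,
\qquad\gamma=\frac9{32}.
\end{gather*}
\end{example}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\tau_0=(1+i\sqrt3)/2$ for $m=3$ and $\tau_0=(1+i)/2$ for $m=4$. At this point $x$ has a pole of order $m$. As $\tau$ descends the line $\Re\tau=\frac12$ to $\tau_0$, the real number $w$ moves from $-\infty$ to the first root $w_1$ of $\Pi$. This root has multiplicity $m$, so $w$ is a local coordinate at $\tau_0$.

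We need a contour around $\tau_0$ on which Lemma~\ref{l1} applies. Put $h=1.25$ for $m=3$ and $h=0.95$ for $m=4$. The coefficients of $J$ are positive, so for $\Im\tau\ge h$ we have $|J(\tau)|\ge2e^{2\pi h}-J(ih)>\kappa$, that is, $|x|<1$.

The component $\mathcal D$ of $\{|x|>1\}$ containing $\tau_0$ is a disc. It lies in the $2m$ triangles of the modular tessellation that have $\tau_0$ as a vertex, because $x\in[0,1]$ on their outer sides. In the triangle with vertices $\tau_0$, $i/\sqrt\ell$, $i\infty$, no point with $\Im\tau\le h$ is hyperbolically farther from $\tau_0$ than $ih$. By reflection the same distance bound holds on all of $\overline{\mathcal D}$. It gives $\Im\tau>0.47$ for $m=3$ and $\Im\tau>0.195$ for $m=4$. Hence $\Im(d\tau)>h$, $|y|<1$ and $f(y)=E(d\tau)$ on $\overline{\mathcal D}$.

Take as contour the curve $|x|=1+\epsilon$ in $\mathcal D$, with $\epsilon$ so small that $|xy|<1$ on it. The only pole of $u^n\omega$ inside is $\tau_0$. By Lemma~\ref{l1} and \eqref{omega}, near the contour
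$$
\Phi(u)\,\omega=E(\tau)\,\d x+\d\langle\vec H\rangle,
$$
and $\langle\vec H\rangle$ is single-valued. Integrating and using \eqref{res}, we get
$$
\gamma\sum_{n=0}^\infty t_nP(n)=\Res_{\tau=\tau_0}E\,\d x.
$$

As in \cite{GZ}, the constant now comes from the behaviour at $x=-\infty$. Put $a_\pm=\frac14\pm\frac\mu2$. The Gauss series in Section~\ref{s2} equals $\sum_\pm C_\pm(-x)^{-a_\pm}(1+O(1/x))$, with power series in $1/x$ in the brackets, where
$$
C_\pm=\frac{\Gamma(\mp\mu)}{\Gamma(a_\mp)\Gamma(1-a_\pm)},\qquad C_+C_-=-\frac{m\cot(\pi/m)}{2\pi}.
$$
The coefficient of $(-x)^{-1}$ in $f$ is $6C_+^2C_-^2$, and $-\d x/x$ has residue $m$ at $\tau_0$. So the residue is $3m^3\cot^2(\pi/m)/(2\pi^2)$. This equals $27/(2\pi^2)$ for $m=3$ and $96/\pi^2$ for $m=4$. Division by $\gamma$ gives \eqref{I}--\eqref{IV}.
\end{proof}

\section{$p$-Adic translation}
\label{s4}

Fix one of the examples and a prime $p$ as in Theorem~\ref{th1}. From now on $O(N^k)$ denotes a quantity whose $p$-adic absolute value, or Gauss norm, is at most a constant times $|N|_p^k$. The constant may depend on $p$ but not on $N$.

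We use rigid cohomology of smooth affine schemes, computed with overconvergent functions over $\Qp$ \cite{LS}. Given a lift $\sigma$ of Frobenius, a Frobenius structure on a connection is a $\sigma$-linear map $\Fr$ that commutes with $\nabla$ and has invertible linearisation. Different lifts are compared by Taylor's formula, and the action of $\Fr$ on cohomology is functorial. On $T$ and $Y$ we let $\sigma$ raise the coordinates to the $p$-th power.

We need the following comparison theorem of Baldassarri and Chiarellotto \cite{BC}. \emph{Let $Y$ be the complement of a relative strict normal crossings divisor in a smooth proper $\Zp$-scheme. Let $\mathcal E$ be an algebraic integrable connection on $Y_{\Qp}$ that is overconvergent and has regular singularities with exponents in $\mathbb Q\cap\Zp$. Then the natural map $H^i_{\mathrm{dR}}(Y_{\Qp},\mathcal E)\to H^i_{\mathrm{rig}}(Y_{\Fp},\mathcal E)$ is an isomorphism.} Our $Y$ is the moduli space $M_{0,5}$, which has such a compactification. Overconvergence follows from the existence of a Frobenius structure.

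Let $\mathcal A$ be the ring of series $\sum a_kX^k$ over $\Qp$ with $a_k\in\Zp$ for $k<p$ and $v_p(a_k)\ge-k/5$ for all $k$. For $\alpha\in\Zp$, the Taylor coefficients of Morita's function $\Gamma_p(\alpha+X)$ are integral for $k<p$ and have valuation at least $-k(\frac1p+\frac1{p-1})$; see \cite{LR}. As $p\ge11$, this series is a unit of $\mathcal A$.

Let $(\alpha_1,\dots,\alpha_k)$ be $(\frac12,\frac12-\mu,\frac12+\mu)$, or $(1,\mu,1-\mu,2\mu,1-2\mu)$, or the list of parameters of $t_n$. Each list is permuted by Dwork's map $\alpha\mapsto\alpha'$, where $p\alpha'-\alpha\in\{0,\dots,p-1\}$. Put $B_n=\prod_j(\alpha_j)_n/n!\in\Zp$. Separating the factors divisible by $p$, we find
\begin{equation}
\label{dwork}
B_{pn+r}=\beta_r(pn)B_n,\qquad0\le r<p,
\end{equation}
with $\beta_r\in\mathcal A$ given by
$$
\beta_r(X)=\prod_{j=1}^k\biggl(\frac{\Gamma_p(\alpha_j+X)\,\Gamma_p(1)}{\Gamma_p(\alpha_j)\,\Gamma_p(1+X)}\prod_{i=0}^{r-1}\frac{X+\alpha_j+i}{X+1+i}\biggr).
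$$

Let $\cM_\alpha=\theta^k-u\prod_j(\theta+\alpha_j)$, with $\theta=\theta_u$, and put
$$
\Psi_N=\sum_{n<N}B_nu^n,\qquad
\Psi(u;\epsilon)=\sum_{n\ge0}u^{n+\epsilon}\prod_j\frac{(\alpha_j+\epsilon)_n}{(1+\epsilon)_n}.
$$
The coefficients of $1,\epsilon,\dots,\epsilon^{k-1}$ in $\Psi(u;\epsilon)$ form a basis of solutions of $\cM_\alpha$. In the next lemma, jets have length $k$.

\begin{lemma}
\label{l3}
The connection of $\cM_\alpha$ has a Frobenius structure such that
$$
\Fr\vec\Psi(u;\epsilon)\equiv\beta_0(p\epsilon)\,\vec\Psi(u;p\epsilon)\pmod{\epsilon^k},\qquad
\Fr\vec\Psi_N=\vec\Psi_{pN}+O(N^k).
$$
\end{lemma}

\begin{proof}
Consider the operator
$$
\varphi\mapsto\sum_{r=0}^{p-1}u^r\bigl(\beta_r(p\theta)\varphi\bigr)(u^p).
$$
By \eqref{dwork} it maps $\Psi_N$ to $\Psi_{pN}$. It maps $\Psi(u;\epsilon)$ to $\beta_0(p\epsilon)\Psi(u;p\epsilon)$, since the required identities between coefficients are analytic in $\epsilon$ and follow from \eqref{dwork} for $\epsilon=0,1,2,\dots$\,. The $i$-th entry of the jet of the image of $\varphi$ is obtained by replacing $\beta_r(p\theta)$ with $(p\theta+r)^i\beta_r(p\theta)$.

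Division with remainder gives $\theta^j=\sum_{i<k}r_{ji}\theta^i+D_j\cM_\alpha$. Here $r_{ji}$ is a polynomial of degree at most $j$ in $1/(1-u)$ over $\Zp$, and the operator $D_j$ has coefficients in $\Zp[1/(1-u)]$. The coefficient of $\theta^j$ in $(p\theta+r)^i\beta_r(p\theta)$ has valuation at least $4j/5$. Replacing each $\theta^j$ by its remainder therefore produces an overconvergent matrix $\mathsf A(u)$. Define $\Fr s=\mathsf A\cdot\sigma^*s$.

The discarded terms involve $\cM_\alpha\Psi(u;\epsilon)=\epsilon^ku^\epsilon$ and $\cM_\alpha\Psi_N=-N^kB_Nu^N$, which gives both formulae. By the first one, $\Fr$ maps a basis of horizontal sections to such a basis. So it commutes with $\nabla$ and its linearisation is invertible.
\end{proof}

Take $\alpha=(1,\mu,1-\mu,2\mu,1-2\mu)$ and $\Lambda=(\theta+\mu)(\theta+2\mu)/(2\mu^2)$. Then $\cM\Lambda=\Lambda\cM_\alpha$, and $\Lambda$ is injective on solutions, so it identifies the connection of $\cM_\alpha$ with $W$. It also maps $\Psi_N$ to $\Phi_N=\sum_{n<N}b_nu^n$. Hence $W$ has a Frobenius structure with
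\begin{equation}
\label{frW}
\Fr\vec\Phi=\vec\Phi,\qquad\Fr\vec\Phi_N=\vec\Phi_{pN}+O(N^5),\qquad\nabla\vec\Phi_N=O(N^5).
\end{equation}

Let $f_\infty=x^{-1}(1+O(1/x))$ be the solution of $\cL$ with exponent $1$ at infinity. Below $\log q$ means $\log x-\log_p\kappa+\log(\kappa q/x)$, with $q$ expanded as a power series in $x$.

\begin{lemma}
\label{l4}
The connection $V$ has a Frobenius structure that multiplies $[\ ,\ ]$ by $p^4$, the jet of $E\log^iq$ by $p^i$, and the jet of $f_\infty$ by $p^2$.
\end{lemma}

\begin{proof}
Let $V_3$ be the connection of Lemma~\ref{l3} for $\alpha=(\frac12,\frac12-\mu,\frac12+\mu)$. Here $\kappa^nB_n$ is $(6n)!/((3n)!\,n!^3)$ or $(4n)!/n!^4$. So $\kappa^{(p-1)\epsilon}\beta_0(p\epsilon)$ equals
$$
\frac{\Gamma_p(6p\epsilon)}{\Gamma_p(3p\epsilon)\Gamma_p(p\epsilon)^3}\qquad\text{or}\qquad\frac{\Gamma_p(4p\epsilon)}{\Gamma_p(p\epsilon)^4}.
$$
Both are $1+O(\epsilon^3)$, because $\log\Gamma_p$ is odd on $p\Zp$. Since $\kappa^{-\epsilon}\Psi(x;\epsilon)\equiv Fq^\epsilon\pmod{\epsilon^3}$, Frobenius multiplies the jet of $F\log^iq$ by $p^i$ for $i=0,1,2$. It therefore multiplies the invariant quadratic form on $V_3$ by $p^2$.

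Multiplication of solutions presents $V$ as the quotient of $\operatorname{Sym}^2V_3$ by the line spanned by $F\cdot F\log^2q-(F\log q)\cdot(F\log q)$. This line is stable under $\Fr$. So $V$ inherits a Frobenius structure, and the first two assertions follow.

At infinity $V_3$ has exponents $\frac12$ and $\frac12\pm\mu$, distinct modulo $\mathbb Z$. The corresponding hypergeometric series converge for $|x|_p>1$. Thus the solution $F_\infty$ of exponent $\frac12$ is an eigenvector of $\Fr$. It is orthogonal to the other two solutions, hence not isotropic, so its eigenvalue is $\pm p$. Finally, $f_\infty=F_\infty^2$.
\end{proof}

These structures make $\mathcal E$ an overconvergent $F$-isocrystal on $Y$, and $\Fr$ commutes with the involution.

\begin{proposition}
\label{p1}
In $H^1_{\mathrm{rig}}(Y,\mathcal E)$ we have $\Fr[\Omega]=p^3[\Omega]$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l2} and the comparison theorem, $H^1_{\mathrm{rig}}(Y,\mathcal E)^+$ has dimension at most one. It therefore suffices to find a functional $\varrho$ on cohomology with $\varrho\circ\Fr=p^3\varrho$ and $\varrho(\Omega)\ne0$.

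An overconvergent closed form with values in $\mathcal E$ is defined on the region $1<|x|<1/|y|<1+\delta$ for small $\delta>0$. There we evaluate it on $\vec\Phi(xy)$. We then pair the first copy of $V$ with the jet of $f_\infty(x)$, and the second with the jet of the solution $E\log^4q$ in the variable $y$. The result is a closed scalar form $A\,\d x/x+B\,\d y/y$, where $A$ and $B$ are polynomials in $\log y$ whose coefficients are Laurent series in $x,y$.

Let $\varrho$ be the coefficient of $x^0$ in $A$. It is constant because $\theta_yA=\theta_xB$, and it vanishes on exact forms. Under $\Fr$, the two pairings contribute $p^4\cdot p^4$, the two eigenvectors contribute $p^{-2}\cdot p^{-4}$, and $\d x/x$ contributes $p$. Hence $\varrho\circ\Fr=p^3\varrho$.

For $\Omega$, the function $A$ is the pairing in $y$ of the jets of $xf_\infty(x)\Phi(xy)$ and $E\log^4q$. The coefficient of $x^0$ in the first of these functions is $1+O(y)$, just like $f(y)$. Comparing the terms of order $y^0$, we see that $\varrho(\Omega)$ equals the pairing of $E$ with $E\log^4q$, which is not zero.
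\end{proof}

\begin{proposition}
\label{p2}
We have $S(pN)=\bigl(\frac Dp\bigr)p^2S(N)+O(N^5)$.
\end{proposition}

\begin{proof}
The curve $C$ has good reduction at $p$, the functions $x,y,u$ are non-constant modulo $p$, and the degree of $u$ is prime to $p$. Remove finitely many residue classes from the $w$-line over $\Zp$, including those of $w_1$, $w_2$ and $\infty$. We can do this so that the remaining open set $X$ has the following properties:
\begin{itemize}
\item the map $u\colon X\to T$ is \'etale;
\item the preimage $C^\circ\subset C$ of $X$ is an \'etale double cover of $X$ and maps to $Y$;
\item the isomorphism $\iota$ is defined on the generic fibre of $C^\circ$.
\end{itemize}

On the boundary annulus of $C^\circ$ with parameter $q$, the map $\iota$ takes $E(\tau)\log^iq$ to $d^{-i}E(d\tau)\log^iq^d$. By Lemma~\ref{l4}, both are eigenvectors of $\Fr$ with eigenvalue $p^i$. So $\iota$ commutes with $\Fr$ on this annulus, and hence on the connected curve $C^\circ$. Consequently the contraction $\langle\ \rangle$ multiplies Frobenius by $p^4$.

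Let $\varepsilon\in W^\vee$ be the first coordinate, so that $\varepsilon(\vec\varphi)=\varphi$. By \eqref{omega}, the contraction of $\Omega$ on $C^\circ$ is $\omega\otimes\varepsilon$. By Proposition~\ref{p1}, its class is an eigenvector of $\Fr$ with eigenvalue $p^{-1}$. The trace map shows that pullback from $X$ to $C^\circ$ is injective on cohomology, so the same holds on $X$.

As $u$ is \'etale, there is a lift $\sigma$ on $X$ with $\sigma^*u=u^p$. For this lift,
$$
\Fr(\omega\otimes\varepsilon)=p^{-1}\omega\otimes\varepsilon+\nabla\xi
$$
with an overconvergent section $\xi$ of $u^*W^\vee$. Evaluate both sides on $\Fr\vec\Phi_N$ and use \eqref{frW}:
\begin{equation}
\label{cong}
\sigma^*\bigl(\Phi_N(u)\,\omega\bigr)=p^{-1}\Phi_{pN}(u)\,\omega+\d\bigl(\xi(\vec\Phi_{pN})\bigr)+O(N^5).
\end{equation}

Take the residue of \eqref{cong} along the boundary annulus of the residue disc of $w_1$, over $\Qp(\sqrt D)$. This operation is bounded for the Gauss norm and kills exact forms. Since $w_1\not\equiv w_2\pmod p$, formula \eqref{res} shows that $\Phi_N(u)\,\omega$ has residue $\gamma S(N)$ at the disc of $w_1$, and $-\gamma S(N)$ at the disc of $w_2$. The map $\sigma$ sends the annulus at $w_1$, with degree $p$, to the annulus at $w_1$ if $\bigl(\frac Dp\bigr)=1$, and to the annulus at $w_2$ otherwise. Therefore
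$$
p\Bigl(\frac Dp\Bigr)\gamma S(N)=p^{-1}\gamma S(pN)+O(N^5).\qedhere
$$
\end{proof}

\section{Supercongruences}
\label{s5}

The constant in Proposition~\ref{p2} is not specified. We now show that the estimate forces the exact identity \eqref{main}.

Let $\alpha_1,\dots,\alpha_5$ be the parameters of $t_n$, and put $A(n)=\prod_j(n+\alpha_j)$. Write $\Zp\langle n\rangle$ and $\Qp\langle n\rangle$ for the rings of power series with coefficients tending to zero, and $\|Q\|$ for the largest absolute value of a coefficient of $Q$. By \eqref{dwork},
$$
t_{pn+r}=g(pn)\,T_r(pn)\,t_n,\qquad
T_r(X)=\prod_{i=0}^{r-1}\frac{zA(X+i)}{(X+i+1)^5}\in\Zp[[X]]\quad(0\le r<p).
$$
Here $g(X)=\beta_0(X)\exp\bigl(Xp^{-1}\log z^{p-1}\bigr)$ lies in $\mathcal A$, and $g(0)=1$. For $Q\in\Qp\langle n\rangle$ define
$$
h_Q(X)=\sum_{r=0}^{p-1}T_r(X)\,Q(X+r),\qquad(UQ)(n)=g(pn)\,h_Q(pn).
$$
Then
\begin{equation}
\label{U}
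\sum_{n<pN}t_nQ(n)=\sum_{n<N}t_n\,(UQ)(n).
\end{equation}
If $Q\in\Zp\langle n\rangle$, then $gh_Q\in\mathcal A$. So $UQ\in\Zp\langle n\rangle$, and its coefficients of degree at least five are divisible by $p^5$.

We also use the operator $(\Delta Q)(n)=zA(n)Q(n+1)-n^5Q(n)$, for which
\begin{equation}
\label{tel}
\sum_{n<N}t_n\,(\Delta Q)(n)=N^5t_NQ(N).
\end{equation}
Since $z-1$ is a unit, $\Delta$ raises degrees by exactly five, both on $\Zp[n]$ and on $\Fp[n]$. In both rings the polynomials of degree at most four form a complement to its image.

\begin{lemma}
\label{l5}
If $Q\in\Qp[n]$ has degree at most four and $\sum_{n<N}t_nQ(n)=O(N^5)$, then $Q=0$.
\end{lemma}

\begin{proof}
The map $Q\mapsto h_Q$ from $\Fp[n]$ to $\Fp[X]/(X^5)$ is onto, by the Chinese remainder theorem. It kills the image of $\Delta$. Indeed, by telescoping,
$$
h_{\Delta Q}=zT_{p-1}(X)A(X+p-1)\,Q(X+p)-X^5Q(X),
$$
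and $\prod_{i<p}A(X+i)\equiv(X^p-X)^5\pmod p$. The cokernel of $\Delta$ has dimension five, so $Q\mapsto h_Q$ is injective on polynomials of degree at most four over $\Fp$.

Call a non-zero $Q\in\Qp\langle n\rangle$ \emph{low} if $\|Q\|$ is attained only by coefficients of degree at most four. Suppose that $Q$ is low and $\|Q\|=1$. By what we have just shown, one of the first five coefficients of $gh_Q$ is a unit. So some coefficient of $UQ$ of degree at most four has valuation at most four. Hence $UQ$ is again low, and $\|UQ\|\ge p^{-4}$.

Now let $Q\ne0$ be as in the statement. By induction, $U^sQ$ is low and $\|U^sQ\|\ge p^{-4s}\|Q\|$. A low series attains its norm at one of the points $n=0,\dots,4$. On the other hand, by \eqref{U},
$$
t_n\,(U^sQ)(n)=\sum_{p^sn\le j<p^s(n+1)}t_jQ(j).
$$
By hypothesis the right-hand side has absolute value at most a constant times $p^{-5s}$. As $t_0,\dots,t_4$ are non-zero, this is a contradiction for large $s$.
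\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Write $UP-\bigl(\frac Dp\bigr)p^2P=\sum_kc_kn^k$. The coefficients $c_k$ tend to zero, and $c_k\in p^5\Zp$ for $k\ge5$. For $k\ge5$ write $n^k=\Delta R_k+Q_k$, with $R_k,Q_k\in\Zp[n]$ and $\deg Q_k\le4$. Summing over $k$, we get
$$
UP-\Bigl(\frac Dp\Bigr)p^2P=p^5\Delta R+Q,\qquad R\in\Zp\langle n\rangle,\quad\deg Q\le4.
$$
By \eqref{U} and \eqref{tel},
$$
S(pN)-\Bigl(\frac Dp\Bigr)p^2S(N)=(pN)^5t_NR(N)+\sum_{n<N}t_nQ(n).
$$
Since $t_N\in\Zp$, Proposition~\ref{p2} shows that the last sum is $O(N^5)$. By Lemma~\ref{l5}, $Q=0$, which proves \eqref{main}. The two congruences are the cases $N=1$ and $N=p^{s-1}$.
\end{proof}

\section{Conclusion}
\label{s6}

One closed form accounts for both the value of each series and its behaviour modulo $p^5$. The constant $1/\pi^2$ is a residue of $E\,\d x$ at an elliptic point. The factor $p^2$ comes from a Frobenius eigenvalue computed at the same point. The Legendre symbol records whether Frobenius exchanges the two poles of $u$.

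Three questions are not settled here. First, Theorem~\ref{th1} omits $p=7,43$ for \eqref{II}, $p=7,19$ for \eqref{III}, and $p=5,7$ for \eqref{IV}. For these primes \eqref{zud} is a finite computation, but our proof of \eqref{main} does not apply. Second, Guillera \cite{Gu24}, following Y.~Zhao, predicts that $R(0)$ is a rational multiple of the value at $3$ of the $p$-adic $L$-function of $\bigl(\frac D\cdot\bigr)$. We have not identified this constant. Third, we have not found a modular equation behind the series of Almkvist and Guillera whose argument involves the golden ratio, so its supercongruences, stated in \cite{Zu26}, are not covered.

\begin{thebibliography}{99}

\bibitem{AG}
\textsc{G.~Almkvist} and \textsc{J.~Guillera},
Ramanujan-like series for $1/\pi^2$ and string theory,
\emph{Exp. Math.} \textbf{21} (2012), 223--234.

\bibitem{Au}
\textsc{K.\,C.~Au},
Wilf--Zeilberger seeds and non-hypergeometric Ap\'ery-like series,
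\emph{J. Symbolic Comput.} \textbf{130} (2025).

\bibitem{BC}
\textsc{F.~Baldassarri} and \textsc{B.~Chiarellotto},
Algebraic versus rigid cohomology with logarithmic coefficients,
in ``Barsotti Symposium in Algebraic Geometry'', \emph{Perspect. Math.} \textbf{15} (Academic Press, 1994), 11--50.

\bibitem{Be}
\textsc{F.~Beukers},
Supercongruences using modular forms,
\emph{Algebra Number Theory} \textbf{20} (2026), 1727--1768.

\bibitem{CDLNS}
\textsc{S.~Chisholm}, \textsc{A.~Deines}, \textsc{L.~Long}, \textsc{G.~Nebe} and \textsc{H.~Swisher},
$p$-Adic analogues of Ramanujan type formulas for $1/\pi$,
\emph{Mathematics} \textbf{1} (2013), 9--30.

\bibitem{CZ}
\textsc{W.~Chu} and \textsc{W.~Zhang},
Accelerating Dougall's $_5F_4$-sum and infinite series involving $\pi$,
\emph{Math. Comp.} \textbf{83} (2014), 475--512.

\bibitem{CN}
\textsc{J.\,H.~Conway} and \textsc{S.\,P.~Norton},
Monstrous moonshine,
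\emph{Bull. London Math. Soc.} \textbf{11} (1979), 308--339.

\bibitem{Coo}
\textsc{S.~Cooper},
\emph{Ramanujan's theta functions} (Springer, Cham, 2017).

\bibitem{Dw}
\textsc{B.~Dwork},
$p$-Adic cycles,
\emph{Publ. Math. IH\'ES} \textbf{37} (1969), 27--115.

\bibitem{Gu03}
\textsc{J.~Guillera},
About a new kind of Ramanujan-type series,
\emph{Exp. Math.} \textbf{12} (2003), 507--510.

\bibitem{Gu24}
\textsc{J.~Guillera},
Heuristic derivation of Zudilin's supercongruences for rational Ramanujan series,
\emph{Preprint} \texttt{arXiv:\,2312.16827} (2023).

\bibitem{GZ}
\textsc{J.~Guillera} and \textsc{W.~Zudilin},
Ramanujan-type formulae for $1/\pi$: The art of translation,
\emph{Preprint} \texttt{arXiv:\,1302.0548} (2013).

\bibitem{LS}
\textsc{B.~Le Stum},
\emph{Rigid cohomology}, Cambridge Tracts in Math. \textbf{172} (Cambridge University Press, 2007).

\bibitem{LR}
\textsc{L.~Long} and \textsc{R.~Ramakrishna},
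Some supercongruences occurring in truncated hypergeometric series,
\emph{Adv. Math.} \textbf{290} (2016), 773--808.

\bibitem{LTYZ}
\textsc{L.~Long}, \textsc{F.-T.~Tu}, \textsc{N.~Yui} and \textsc{W.~Zudilin},
Supercongruences for rigid hypergeometric Calabi--Yau threefolds,
\emph{Adv. Math.} \textbf{393} (2021), 108058.

\bibitem{RRV}
\textsc{D.\,P.~Roberts} and \textsc{F.~Rodriguez Villegas},
Hypergeometric supercongruences,
in ``2017 MATRIX Annals'' (Springer, Cham, 2019), 435--439.

\bibitem{Zu07}
\textsc{W.~Zudilin},
Quadratic transformations and Guillera's formulae for $1/\pi^2$,
\emph{Math. Notes} \textbf{81} (2007), 297--301.

\bibitem{Zu09}
\textsc{W.~Zudilin},
Ramanujan-type supercongruences,
\emph{J. Number Theory} \textbf{129} (2009), 1848--1857.

\bibitem{Zu26}
\textsc{W.~Zudilin},
A supercongruence fantasy on Fibonacci and Lucas (after Guillera),
\emph{Preprint} \texttt{arXiv:\,2602.06679} (2026).

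\end{thebibliography}
\end{document}
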